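\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\begin{document}

\title{Coulomb's law for solitons in Abelian Gauge Theories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
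We study the Klein--Gordon--Maxwell equations with a nonnegative potential $W$
and a fixed coupling constant. We prove that the solitons of least energy per
unit charge, when they are slow and far apart, move as point particles which
obey Newton's equations with the Coulomb force. The result holds for any number
of solitons and on the whole time axis; in particular two solitons scatter
according to Rutherford's formula. The coupling is only required to allow
binding, and no symmetry, uniqueness or nondegeneracy of the solitons is
assumed.
\end{abstract}
\tableofcontents

\section{Introduction}

A charged soliton is a candidate for a classical particle with finite
self-energy. Its motion is already determined by the field equations, so the
force between two such particles cannot be postulated: it has to be deduced.
The purpose of this paper is to deduce it.

Benci and Fortunato \cite{BF} proved that Abelian gauge theories with a potential
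$W\geq0$ have solitary waves when the coupling is small. Stable solitary waves
(charged $Q$-balls) were obtained by Long \cite{Long} and by Benci and Fortunato
\cite{BF11}, \cite{BF14}. The closest result on their motion is due to Long and
Stuart \cite{LS}: as the coupling $q$ tends to zero, \emph{one} soliton in a
slowly varying \emph{external} field obeys the Lorentz force law for times of
order $1/q$. For several solitons there are numerical simulations \cite{KC}. In
a related model, Benci \cite{Be} discusses their particle behavior under the
assumption that they stay far apart and that their deformation can be neglected.

Here we take $q$ fixed and consider $N$ solitons which interact through their
own field. We show that they follow the Coulomb $N$-body problem for all
$t\in\R$. As far as we know, this had not been proved even on a bounded interval
of the natural time scale.

\subsection{The field equations}

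The unknowns are a matter field $\psi:\R\times\R^{3}\to\mathbb{C}$ and real
potentials $(\varphi,\bA)$. For $q>0$ we set
\[
D_{t}=\partial_{t}+iq\varphi,\quad \bD=\nabla-iq\bA,\quad
\bE=-\partial_{t}\bA-\nabla\varphi,\quad \bH=\nabla\times\bA .
\]
The Klein--Gordon--Maxwell equations are
\begin{equation}
\begin{gathered}
D_{t}^{2}\psi-\bD^{2}\psi+W'(\psi)=0,\\
\nabla\cdot\bE=\rho:=-q\operatorname{Im}(\bar\psi D_{t}\psi),\qquad
\nabla\times\bH-\partial_{t}\bE=q\operatorname{Im}(\bar\psi\,\bD\psi).
\end{gathered}
\label{kgm}
\end{equation}
The potential $W$ is a smooth function on $\mathbb{C}$ which depends only on
$|\psi|$. Its restriction to the real axis is assumed to satisfy:

\medskip
$W_{1})$ $W\geq0$, $W(0)=0$, $W''(0)=m^{2}$ with $m>0$;

$W_{2})$ $W(u_{0})<\frac12m^{2}u_{0}^{2}$ for some $u_{0}>0$;

$W_{3})$ there is $C$ such that $W(u')\leq CW(u)$ whenever $0\leq u'\leq u$;

$W_{4})$ there are $C$ and $0<p<4$ such that $|W''(u)|\leq C(1+|u|^{p})$.
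\medskip

\noindent Every smooth potential in the class of \cite{BF} has these properties.
An example is $W=\frac12m^{2}\log(1+|\psi|^{2})$.

By a \emph{state} we mean a set of Cauchy data $(\psi,D_{t}\psi,\bA,\bE)$ of
finite energy which satisfies $\nabla\cdot\bE=\rho$. It is \emph{regular} if, in
the Coulomb gauge, $\bA\in L^{6}$ and
\[
(\psi,D_{t}\psi,\nabla\bA,\bE)\in H^{2}\times H^{1}\times H^{1}\times H^{1}.
\]
Under our assumptions every regular state generates a unique solution of
(\ref{kgm}), defined for all $t\in\R$ and continuous with values in this space;
see \cite[\S1.2.1]{LS}, which builds on \cite{KM} and \cite{Long}. All the
solutions in this paper are of this kind.

\subsection{Energy, charge and momentum}

We put $L=\frac12|D_{t}\psi|^{2}-\frac12|\bD\psi|^{2}-W(\psi)$ and
$e^{\rm em}=\frac12(|\bE|^{2}+|\bH|^{2})$. The energy density, the momentum
density and the stress tensor are
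\begin{align*}
e&=|D_{t}\psi|^{2}-L+e^{\rm em},\qquad
\bp=-\operatorname{Re}(\overline{D_{t}\psi}\,\bD\psi)+\bE\times\bH,\\
T&=\operatorname{Re}(\overline{\bD\psi}\otimes\bD\psi)+L\,I+T^{\rm em},\qquad
T^{\rm em}=e^{\rm em}I-\bE\otimes\bE-\bH\otimes\bH .
\end{align*}
They satisfy the conservation laws
\begin{equation}
\partial_{t}e+\nabla\cdot\bp=0,\qquad\partial_{t}\bp+\nabla\cdot T=0.
\label{cons}
\end{equation}
The energy $\cE=\int e\,dx$ and the quantity
$\sigma=-\int\operatorname{Im}(\bar\psi D_{t}\psi)\,dx$ do not depend on time.
The electric charge is $q\sigma$.

\subsection{Ground states}

The quotient $\cE/\sigma$ is called the hylenic ratio in \cite{BF14}. Let
\[
\omega=\inf\{\cE/\sigma:\text{ states with }\sigma>0\}.
\]
For small waves the corresponding infimum is $m$, so matter binds when
\begin{equation}
\omega<m. \label{hylo}
\end{equation}
This is the hylomorphy condition on which the existence theorems of \cite{BF}
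and \cite{BF14} rest. It holds precisely for $q$ in an interval $(0,q_{\ast})$,
with $0<q_{\ast}\leq\infty$ (see section \ref{stat}).

We shall see that under (\ref{hylo}) the infimum is attained by standing waves
\begin{equation}
\psi=u(x)e^{-i\omega t},\quad u\geq0,\quad\bA=0,\quad\varphi=\phi(x),
\label{sw}
\end{equation}
which we call \emph{ground states}. The energy of a ground state is called its
\emph{mass} $M$. Its electric charge is $Q=qM/\omega$.

\subsection{Coulomb's law in Abelian gauge theories}

Point particles with masses $M_{j}$ and charges $Q_{j}$ move according to
\begin{equation}
M_{j}\ddot\xi_{j}=\mathbf{F}_{j}(\xi):=\sum_{k\neq j}\frac{Q_{j}Q_{k}}{4\pi}
\frac{\xi_{j}-\xi_{k}}{|\xi_{j}-\xi_{k}|^{3}},\qquad j=1,\dots,N.
\label{newton}
\end{equation}
The forces are repulsive, so all solutions are global. If $\xi$ is a solution,
so is $\eps^{-2}\xi(\eps^{3}t)$; it has velocities of order $\eps$ and distances
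of order at least $\eps^{-2}$. Our result is the following.

\begin{theorem}
\label{gen}Let $W$ satisfy $W_{1}),\dots,W_{4})$ and let $0<q<q_{\ast}$. Then
ground states exist. Take any $N$ of them, with masses $M_{j}$ and charges
$Q_{j}$, and any solution $\xi$ of (\ref{newton}). For small $\eps>0$ there are
a solution of (\ref{kgm}) and $C^{1}$ curves $X_{j}^{\eps}(t)$ with the
following properties as $\eps\to0$. Uniformly in $t\in\R$, the solution consists
of $N$ ground states of masses $M_{j}+o(1)$, located at
$X_{j}^{\eps}(t)+o(\eps^{-2})$, and of a remainder of energy $o(1)$. Moreover
$\eps^{2}X_{j}^{\eps}(0)\to\xi_{j}(0)$ and
\[
\sup_{t\in\R}\left|\eps^{-1}\dot X_{j}^{\eps}(t)-\dot\xi_{j}(\eps^{3}t)\right|
\to0 .
\]
\end{theorem}

The conclusion is not confined to specially constructed solutions. It holds for
all initial data with the right positions, momenta and energy (theorem
\ref{main}), and it includes the fact that the radiated energy is negligible
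compared with the energy $\eps^{2}$ of the motion.

Since the convergence is uniform in time, it determines the outcome of a
scattering process. For $N=2$, consider a solution of (\ref{newton}) with
relative speed $v$ at infinity and impact parameter $\ell$. Between $t=-\infty$
and $t=+\infty$ the relative velocity of the two solitons turns by the angle
$\Theta+o(1)$, where
\[
\tan\frac{\Theta}{2}=\frac{Q_{1}Q_{2}(M_{1}+M_{2})}{4\pi M_{1}M_{2}\,\ell v^{2}}.
\]
This is Rutherford's formula.

The theorem concerns ground states with charges of the same sign. It does not
cover the other stable $Q$-balls, it gives no rate of convergence, and it does
not assert that the remainder disperses.

For rigid charges, on which the Lorentz force is imposed from the start, Kunze
and Spohn \cite{KS} derived (\ref{newton}) and its Darwin correction for times
of order $\eps^{-3}$. The slow motion of monopoles and of magnetic vortices was
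justified on finite time intervals by Stuart \cite{St} and by Gustafson and
Sigal \cite{GS}. For the Hartree equation, where the force is instantaneous,
special solutions which follow $N$-body orbits as $t\to+\infty$ were constructed
by Krieger, Martel and Rapha\"el \cite{KMR} and by Wu (see \cite{Wu} and its
references). These results on solitons use the spectrum of the linearized
operator. For (\ref{kgm}) such information seems to be available only for $q$
close to zero, and we never linearize around a soliton.

The proof uses several ideas from other problems. The existence of ground states
follows the plan of Frank and Lieb \cite{FL} for the liquid drop model, with the
averaging over planes of Frank, Killip and Nam \cite{FKN}. On bounded intervals
of $\eps^{3}t$ we combine a sharp lower bound for the energy with the balance of
momentum, as Jerrard \cite{Je} and Lin \cite{Lin} did for Ginzburg--Landau
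vortices. For large times we use a convex function of $x/t$, as in the
propagation estimates of Graf \cite{Gr}; almost monotone quantities were applied
to multi-solitons by Martel, Merle and Tsai \cite{MMT}. The specific difficulty
here is that the Maxwell stress is not a positive tensor, so monotonicity is
lost when the solitons are cut out of the weight. We recover it from a virial
inequality around each soliton, used at many scales together with Widman's hole
filling iteration \cite{Wi}.

\section{Motion of solitons in Abelian Gauge Theories}

We now give a more precise statement, which contains theorem \ref{gen}, and
prove it.

\subsection{Statement of the main theorem\label{stat}}

We describe a state by gauge invariant real quantities. Let $u=|\psi|$ and,
where $u>0$, write
\[
D_{t}\psi=(a-ib)\frac{\psi}{u},\qquad\bD\psi=(\nabla u+i\bk)\frac{\psi}{u}.
\]
On $\{u=0\}$, where $\bD\psi=0$ almost everywhere, put $a=|D_{t}\psi|$, $b=0$,
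$\bk=0$. Then $\rho=qub$ and $e=e_{0}+e_{1}$, with
\[
e_{0}=\tfrac12\left(|\nabla u|^{2}+b^{2}+|\bE|^{2}\right)+W(u),\qquad
e_{1}=\tfrac12\left(a^{2}+|\bk|^{2}+|\bH|^{2}\right),
\]
and
\begin{equation}
\bp=-a\nabla u+b\bk+\bE\times\bH,\qquad|\bp|\leq2\sqrt{e_{0}e_{1}}. \label{mom}
\end{equation}

We call $w=(u,b)$ the \emph{profile} of the state. It belongs to the real
Hilbert space $X=H^{1}(\R^{3})\times L^{2}(\R^{3})$, whose norm is denoted by
$\|\cdot\|$. For any $w=(u,b)\in X$ we have $ub\in L^{1}\cap L^{6/5}$. Let
$\phi_{w}\in\dot H^{1}$ solve $-\Delta\phi_{w}=qub$, and set
$\bE_{w}=-\nabla\phi_{w}$,
\[
\cE_{0}(w)=\int\left[\tfrac12\left(|\nabla u|^{2}+b^{2}+|\bE_{w}|^{2}\right)
+W(u)\right]dx,\qquad\sigma(w)=\int ub\,dx,
\]
\[
F_{\lambda}=\cE_{0}-\lambda\sigma,\qquad F=F_{\omega}.
\]
For a state with profile $w$ the field $\bE-\bE_{w}$ has zero divergence, hence
it is orthogonal to $\bE_{w}$. Therefore
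\begin{equation}
\cE-\omega\sigma=F(w)+\tfrac12\|\bE-\bE_{w}\|_{L^{2}}^{2}+\int e_{1}\,dx.
\label{split}
\end{equation}
Conversely, for $w\in X$ the state $(u,-ib,0,\bE_{w})$ has $\cE=\cE_{0}(w)$ and
$\sigma=\sigma(w)$. So $\omega$ is the infimum of $\cE_{0}/\sigma$ on
$\{\sigma>0\}$, and
\[
F\geq0\quad\text{on }X.
\]

Let $u$ be equal to $u_{0}$ on a large ball and go to zero in a layer of width
one. By $W_{2})$ we have $\int(|\nabla u|^{2}+2W(u))=\lambda^{2}\int u^{2}$ with
$0<\lambda<m$, and the pair $(u,\lambda u)$ has ratio $\lambda+O(q^{2})$. For
fixed $w$ the energy $\cE_{0}(w)$ is continuous and nondecreasing in $q$. Hence
(\ref{hylo}) holds exactly on a nonempty interval $(0,q_{\ast})$. From now on
$q$ is fixed in this interval.

The set of ground states is
\[
\cG=\{g=(u,b)\in X:\ g\neq0,\ u\geq0,\ F(g)=0\},
\]
and we put $M(g)=\cE_{0}(g)$, $Q(g)=q\sigma(g)$. The equation $F'(g)=0$ reads
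\begin{equation}
b=(\omega-q\phi_{g})u,\qquad-\Delta u+W'(u)=(\omega-q\phi_{g})^{2}u, \label{EL}
\end{equation}
so $g$ is the profile of a solution of the form (\ref{sw}).

Fix $g_{1},\dots,g_{N}\in\cG$, with masses $M_{j}$ and charges $Q_{j}$, and a
solution $\xi(s)$ of (\ref{newton}). The Hamiltonian of (\ref{newton}) is
\[
\cH(\xi,P)=\sum_{j}\frac{|P_{j}|^{2}}{2M_{j}}+V(\xi),\qquad
V(\xi)=\sum_{j<k}\frac{Q_{j}Q_{k}}{4\pi|\xi_{j}-\xi_{k}|}.
\]
Let $\cH_{0}$ be its value on our solution, and let $x_{j}=\eps^{-2}\xi_{j}(0)$.
A family of regular states depending on $\eps$ is called \emph{well prepared}
if, as $\eps\to0$,
\begin{equation}
\begin{gathered}
\Big\|w-\sum_{j}g_{j}(\cdot-x_{j})\Big\|\to0,\qquad
\frac1\eps\int_{B(x_{j},2/\eps)}\bp\,dx\to M_{j}\dot\xi_{j}(0),\\
\cE-\omega\sigma\leq\eps^{2}\cH_{0}+o(\eps^{2}).
\end{gathered}
\label{wp}
\end{equation}

\begin{theorem}
\textbf{(Main theorem)}\ \label{main}Let $W$ satisfy $W_{1}),\dots,W_{4})$ and
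let $0<q<q_{\ast}$.

a) $\cG$ is not empty, and there is a compact set $\cG_{0}\subset\cG$ which
contains a translate of every ground state.

b) For any $g_{1},\dots,g_{N}\in\cG_{0}$ and any solution $\xi$ of
(\ref{newton}) there is a well prepared family.

c) Take any such well prepared family as initial data for (\ref{kgm}). For small
$\eps$ there are $C^{1}$ curves $\xi_{j}^{\eps}:\R\to\R^{3}$ such that
\begin{equation}
\sup_{s\in\R}\left(|\dot\xi_{j}^{\eps}(s)-\dot\xi_{j}(s)|
+\frac{|\xi_{j}^{\eps}(s)-\xi_{j}(s)|}{1+|s|}\right)\to0. \label{traj}
\end{equation}
Moreover there are $x_{j}^{\eps}(s)\in\R^{3}$ and $g_{j}^{\eps}(s)\in\cG_{0}$
such that the solution at time $t=\eps^{-3}s$ satisfies, uniformly in $s\in\R$,
\begin{equation}
\Big\|w-\sum_{j=1}^{N}g_{j}^{\eps}(\cdot-x_{j}^{\eps})\Big\|\to0,\qquad
\eps^{2}x_{j}^{\eps}-\xi_{j}^{\eps}\to0,\qquad M(g_{j}^{\eps})\to M_{j},
\label{shape}
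\end{equation}
\begin{equation}
\int_{\Omega}\left(|D_{t}\psi|^{2}+|\bD\psi|^{2}+|\psi|^{2}+|\bH|^{2}\right)dx
+\|\bE-\bE_{w}\|_{L^{2}}^{2}=o(\eps^{2}), \label{rad}
\end{equation}
where $\Omega$ is the complement of the balls $B(x_{j}^{\eps},2/\eps)$.
\end{theorem}

By (\ref{split}) and (\ref{wp}), the components $a,\bk,\bH,\bE-\bE_{w}$ are
$O(\eps)$ in $L^{2}(\R^{3})$ at all times. Thus (\ref{shape}) describes the
whole state, and theorem \ref{gen} follows with
$X_{j}^{\eps}(t)=\eps^{-2}\xi_{j}^{\eps}(\eps^{3}t)$.

\subsection{The variational framework}

In this section we prove parts a) and b). We fix a smooth nonincreasing function
$\zeta$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, such that
$\sqrt{1-\zeta^{2}}$ is smooth. We shall use Lions' lemma
\cite[Lemma I.1]{Li}: a bounded sequence in $H^{1}(\R^{3})$ which does not tend
to zero in $L^{4}$ has a subsequence which, after translations, converges weakly
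to a nonzero limit.

\begin{lemma}
\label{basic}(i) $\|u\|_{L^{2}}^{2}\leq C(\cE_{0}(w)+\cE_{0}(w)^{5/3})$.

(ii) If $0\leq\lambda<m$, then
$F_{\lambda}(w)\geq c_{\lambda}\|w\|^{2}-C\|u\|_{L^{4}}^{4}$ with
$c_{\lambda}>0$.

(iii) If $w_{n}\rightharpoonup w$ in $X$, then
$F_{\lambda}(w_{n})=F_{\lambda}(w)+F_{\lambda}(w_{n}-w)+o(1)$, and the same is
true for $\sigma$.
\end{lemma}

\begin{proof}
By $W_{1})$ and $W_{3})$ we have $W(u)\geq c\min(u^{2},1)$. Together with
\[
\int_{|u|>1}u^{2}\leq|\{|u|>1\}|^{2/3}\|u\|_{L^{6}}^{2}
\]
this gives (i). Since $W$ is even, smooth and nonnegative,
$W(u)\geq\frac12m^{2}u^{2}-Cu^{4}$, which gives (ii).

Statement (iii) is the splitting property of \cite{BF14}. Write
$w_{n}-w=(u_{n}',b_{n}')$. The quadratic terms clearly split. Next,
\[
|W(u+u_{n}')-W(u)-W(u_{n}')|\leq C|u||u_{n}'|(1+|u|^{4}+|u_{n}'|^{4}).
\]
The integral of the right side tends to zero, because
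$|u_{n}'|\rightharpoonup0$ in $L^{2}$ and in $L^{6}$, and
$|u_{n}'|^{5}\rightharpoonup0$ in $L^{6/5}$. Finally, $u_{n}'b\to0$ and
$u_{n}'b_{n}'\rightharpoonup0$ in $L^{6/5}$, while $ub_{n}'\to0$ in
$\dot H^{-1}$, since multiplication by $u\in L^{3}$ is compact from $L^{2}$ to
$\dot H^{-1}$. So $\bE_{w_{n}}=\bE_{w}+\bE_{w_{n}-w}+o(1)$ in $L^{2}$, with
$\bE_{w_{n}-w}\rightharpoonup0$, and the electric energy splits too.
\end{proof}

If $\sum_{j}\chi_{j}^{2}=1$ and $\rho_{j}=q\chi_{j}^{2}ub$, a direct computation
gives
\begin{equation}
\begin{aligned}
F_{\lambda}(w)={}&\sum_{j}F_{\lambda}(\chi_{j}w)
+\sum_{j<k}\iint\frac{\rho_{j}(x)\rho_{k}(x')}{4\pi|x-x'|}\,dx\,dx'\\
&-\frac12\int\sum_{j}|\nabla\chi_{j}|^{2}u^{2}dx
+\int\Big[W(u)-\sum_{j}W(\chi_{j}u)\Big]dx .
\end{aligned}
\label{ims}
\end{equation}

\begin{proposition}
\label{exist}$\cG$ is not empty and $\omega>0$. On $\cG$ the quantities $\|g\|$,
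$M(g)$, $Q(g)$ lie between two positive constants.
\end{proposition}

\begin{proof}
First we determine the best $b$ for a given $u\geq0$, $u\neq0$. By
\cite[section 2.2 and Lemma 9]{BF}, the equation
$-\Delta\Phi+q^{2}u^{2}\Phi=qu^{2}$ has a solution $\Phi\in\dot H^{1}$ with
$0\leq q\Phi\leq1$. Put $\beta=u(1-q\Phi)\geq0$. Then
$\bE_{(u,\beta)}=-\nabla\Phi$, and for every $b$
\[
\int\left(b\beta+\bE_{(u,b)}\cdot\bE_{(u,\beta)}\right)dx=\sigma(u,b).
\]
By the Cauchy--Schwarz inequality, the only minimizer of $\cE_{0}(u,\cdot)$ at a
given $\sigma>0$ is a positive multiple of $\beta$. In particular $b\geq0$ for
every ground state. Also, passing from $(u,b)$ to $(|u|,b\operatorname{sgn}u)$
preserves $\sigma$ and does not increase $\cE_{0}$.

Let $\omega_{K}=\inf\{\cE_{0}/\sigma:0<\sigma\leq K\}$. It decreases to $\omega$
as $K\to\infty$, and we take $K$ so large that $\omega_{K}<m$. There is a
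minimizing sequence with $u_{n},b_{n}\geq0$, and it is bounded by lemma
\ref{basic}(i). If $\omega_{K}<\lambda<m$, then $F_{\lambda}(w_{n})\leq0$ for
large $n$, so
\[
c_{\lambda}\|w_{n}\|^{2}\leq C\|u_{n}\|_{L^{4}}^{4}
\leq C\|u_{n}\|_{L^{4}}^{2}\|w_{n}\|^{2}.
\]
By Lions' lemma we may assume $w_{n}\rightharpoonup w\neq0$. The functions
$u_{n}b_{n}\geq0$ converge to $ub$ as distributions, hence
$0\leq\sigma(w)\leq K$ and $\limsup\sigma(w_{n}-w)\leq K$. Now
$F_{\omega_{K}}\geq0$ on $\{\sigma\leq K\}$. Therefore $F_{\omega_{K}}(w)\geq0$
and, after multiplying $b_{n}-b$ by a factor $1-o(1)$ if necessary, we see that
$\liminf F_{\omega_{K}}(w_{n}-w)\geq0$. Since $F_{\omega_{K}}(w_{n})\to0$, lemma
\ref{basic}(iii) gives $F_{\omega_{K}}(w)=0$. Thus
$\omega_{K}\sigma(w)=\cE_{0}(w)>0$, and $\omega_{K}$ is attained.

We claim that $\sigma(w)\leq K_{0}$, with $K_{0}$ independent of $K$. For a unit
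vector $\bn$ and $l\in\R$, use (\ref{ims}) with $\lambda=\omega_{K}$,
$\chi_{1}=\zeta(\bn\cdot x-l)$ and $\chi_{2}=\sqrt{1-\chi_{1}^{2}}$. Both pieces
have $\sigma\leq K$, so by $W_{3})$
\[
\iint\frac{\chi_{1}^{2}(x)\chi_{2}^{2}(x')\rho(x)\rho(x')}{4\pi|x-x'|}\,dx\,dx'
\leq C\int_{1\leq\bn\cdot x-l\leq2}\left(u^{2}+W(u)\right)dx .
\]
From $\chi_{1}^{2}(x)\chi_{2}^{2}(x')\geq\chi_{1}^{2}(x)-\chi_{1}^{2}(x')$ we
get $\int\chi_{1}^{2}(x)\chi_{2}^{2}(x')\,dl\geq(\bn\cdot(x'-x))_{+}$, and the
average of the last expression over $\bn$ is $|x-x'|/4$. So we integrate in $l$
and average over $\bn$. Using lemma \ref{basic}(i) and
$\cE_{0}(w)\leq m\sigma(w)$, we obtain
\[
q^{2}\sigma(w)^{2}\leq C\left(\sigma(w)+\sigma(w)^{5/3}\right),
\]
which proves the claim.

It follows that $\omega_{K}$ is constant for large $K$. Hence $\omega$ is
positive and attained. The last argument, with $\lambda=\omega$, applies to every
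$g\in\cG$ and gives the upper bounds. The lower bounds follow from lemma
\ref{basic}(ii) and (i).
\end{proof}

\begin{lemma}
\label{dec}Let $w_{n}$ be bounded in $X$, with $u_{n}\geq0$ and $F(w_{n})\to0$.
Then, along a subsequence,
\begin{equation}
w_{n}=\sum_{j=1}^{N'}g_{j}'(\cdot-x_{j,n})+o(1)\ \text{ in }X,\qquad
|x_{j,n}-x_{k,n}|\to\infty\quad(j\neq k), \label{bumps}
\end{equation}
where $g_{j}'\in\cG$ and $0\leq N'\leq C\sup\|w_{n}\|^{2}$.
\end{lemma}

\begin{proof}
Suppose that some $g_{j}'$, $x_{j,n}$ have been found (none at the beginning),
and that the remainder $w_{n}'$ satisfies $F(w_{n}')\to0$ and
$w_{n}'(\cdot+x_{j,n})\rightharpoonup0$ for each $j$. If its first component
tends to zero in $L^{4}$, then $w_{n}'\to0$ by lemma \ref{basic}(ii), and we
stop. Otherwise $w_{n}'(\cdot+x_{n})\rightharpoonup g'\neq0$ along a
subsequence. The points $x_{n}$ diverge from the previous ones, so $g'$ is also
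the weak limit of $w_{n}(\cdot+x_{n})$ and its first component is nonnegative.
Since $F\geq0$, lemma \ref{basic}(iii) shows that $g'\in\cG$ and that $F$ tends
to zero on the new remainder. Each step lowers the squared norm of the remainder
by $\|g'\|^{2}+o(1)$, and $\|g'\|\geq c$. So the process ends.
\end{proof}

Given points $x_{j}$ at mutual distances at least $8R$, we set
\begin{equation}
\chi_{j}=\zeta(|x-x_{j}|/R)\quad(j\geq1),\qquad
\chi_{0}=\Big(1-\sum_{j\geq1}\chi_{j}^{2}\Big)^{1/2}. \label{cut}
\end{equation}

\begin{lemma}
\label{inter}Assume (\ref{bumps}), and define $\chi_{j}$ by (\ref{cut}) with
$R=R_{n}\to\infty$, where $8R_{n}\leq|x_{j,n}-x_{k,n}|$ for $j\neq k$. Then for
large $n$
\[
F(w_{n})\geq\sum_{j\geq1}F(\chi_{j}w_{n})
+\sum_{1\leq j<k}\frac{Q(g_{j}')Q(g_{k}')+o(1)}{4\pi|x_{j,n}-x_{k,n}|}
+c\|\chi_{0}w_{n}\|^{2}-o(R_{n}^{-2}),
\]
where $c>0$ depends only on $W$ and $q$.
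\end{lemma}

\begin{proof}
We drop the index $n$ and examine the terms of (\ref{ims}). Let $U$ be the
complement of the balls $B(x_{j},R)$. We have
$(\chi_{j}w)(\cdot+x_{j})\to g_{j}'$ and $\chi_{0}w\to0$ in $X$, and
$\|u\|_{L^{\nu}(U)}\to0$ for $2\leq\nu\leq6$. Hence the gradient term is
$o(R^{-2})$, and $F(\chi_{0}w)\geq\frac12c_{\omega}\|\chi_{0}w\|^{2}$.

The derivative of $W(u)-\frac12m^{2}u^{2}$ is $O(|u|^{3}+|u|^{5})$, and
$1-\chi_{j}\leq\chi_{0}^{2}$ on the support of $\chi_{j}$. So the last term of
(\ref{ims}) is at most, in absolute value,
\[
C\int\chi_{0}^{2}(u^{4}+u^{6})\,dx\leq C\|\chi_{0}u\|_{L^{6}}^{2}
\left(\|u\|_{L^{3}(U)}^{2}+\|u\|_{L^{6}(U)}^{4}\right)=o(\|\chi_{0}w\|^{2}).
\]
The interaction of $\rho_{0}$ with $\rho_{j}$ is bounded by
$\|\phi_{\chi_{j}w}\|_{L^{6}(U)}\|\rho_{0}\|_{L^{6/5}}=o(\|\chi_{0}w\|^{2})$.

Finally let $1\leq j<k$. The densities $\rho_{j}(\cdot+x_{j})$ and
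$\rho_{k}(\cdot+x_{k})$ converge in $L^{1}$. On the product of their supports
the function $|x_{j}-x_{k}|/|x_{j}-x_{k}+x-x'|$ is at most $2$, and it tends to
$1$ pointwise. This gives the Coulomb term.
\end{proof}

If $N'\geq2$, we may take $8R_{n}$ equal to the least of the distances. We get
\begin{equation}
F(w_{n})\min_{j\neq k}|x_{j,n}-x_{k,n}|\geq c>0\quad\text{for large }n,
\label{sep}
\end{equation}
with $c$ depending only on $W$ and $q$.

\medskip
\begin{proof}[Proof of theorem \ref{main}, a)]
Apply lemma \ref{dec} to a sequence in $\cG$. Then $N'\geq1$ by proposition
\ref{exist}, and $N'\leq1$ by (\ref{sep}). Thus $\cG$ is compact up to
translations, and we can take
$\cG_{0}=\{g\in\cG:\int_{B(0,1)}u^{2}\geq c\}$ with $c>0$ small.
\end{proof}

The next lemma is a form of von Laue's theorem. It is the reason why the
inertial mass of a soliton equals its energy.

\begin{lemma}
\label{laue}For $g=(u,b)\in\cG$ and $v\in\R^{3}$,
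\[
\int\left[(v\cdot\nabla u)^{2}+|v|^{2}b^{2}+|v\times\bE_{g}|^{2}\right]dx
=M(g)|v|^{2}.
\]
\end{lemma}

\begin{proof}
We may take $v=(1,0,0)$. Call the integral $2I_{1}$ and put $I_{2}=M(g)-I_{1}$.
Write $\bE_{g}=(E_{1},E_{2},E_{3})$. For $\lambda>0$ consider the functions $u$,
$b/\lambda$ and $(E_{1},E_{2}/\lambda,E_{3}/\lambda)$, evaluated at
$(x^{1}/\lambda,x^{2},x^{3})$. They satisfy Gauss' law, they have the same
$\sigma$ as $g$, and their energy is $\lambda^{-1}I_{1}+\lambda I_{2}$. This
must be minimal at $\lambda=1$, so $I_{1}=I_{2}$.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}, b)]
Write $g_{j}=(u_{j},b_{j})$ and $v_{j}^{0}=\dot\xi_{j}(0)$. Lemma \ref{inter},
applied to the constant sequence $g_{j}$ with $R=1/\eps$, gives
$F(\zeta(\eps|x|)g_{j})=o(\eps^{2})$. By (\ref{EL}) and density there are
$0\leq u_{j}^{\eps}\in C_{0}^{\infty}(B(0,3/\eps))$ and
$\phi_{j}^{\eps}\in C_{0}^{\infty}(\R^{3})$ such that, with
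$b_{j}^{\eps}=(\omega-q\phi_{j}^{\eps})u_{j}^{\eps}$,
\[
u_{j}^{\eps}\to u_{j}\text{ in }H^{1},\qquad
\phi_{j}^{\eps}\to\phi_{g_{j}}\text{ in }\dot H^{1},\qquad
F(u_{j}^{\eps},b_{j}^{\eps})=o(\eps^{2}).
\]
We translate all the functions with index $j$ to the point $x_{j}$ and set
\begin{gather*}
\psi=\sum_{j}u_{j}^{\eps}e^{i\eps\omega v_{j}^{0}\cdot x},\qquad
D_{t}\psi=-\sum_{j}\left(\eps v_{j}^{0}\cdot\nabla u_{j}^{\eps}
+ib_{j}^{\eps}\right)e^{i\eps\omega v_{j}^{0}\cdot x},\\
\bA=\eps\sum_{j}v_{j}^{0}\phi_{j}^{\eps},\qquad\bE=\bE_{w}.
\end{gather*}
Here $\psi$, $D_{t}\psi$, $\bA$ are smooth with compact support, so the state is
regular. Its profile is $w=\sum(u_{j}^{\eps},b_{j}^{\eps})$. The supports of the
summands are disjoint, hence $F(w)=\eps^{2}V(\xi(0))+o(\eps^{2})$. Up to
$o(\eps)$ in $L^{2}$,
\[
a=-\eps\sum v_{j}^{0}\cdot\nabla u_{j},\qquad\bk=\eps\sum v_{j}^{0}b_{j},\qquad
\bH=\eps\sum v_{j}^{0}\times\bE_{g_{j}}.
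\]
By lemma \ref{laue},
$\int e_{1}=\frac12\eps^{2}\sum M_{j}|v_{j}^{0}|^{2}+o(\eps^{2})$. By
(\ref{mom}) and the polarized form of the same lemma, the momentum in
$B(x_{j},2/\eps)$ is $\eps M_{j}v_{j}^{0}+o(\eps)$. Now (\ref{wp}) follows from
(\ref{split}).
\end{proof}

\subsection{Preliminary lemmas}

From now on we consider the solutions generated by a well prepared family. In
this section all the symbols $o(\cdot)$, $O(\cdot)$ refer to $\eps\to0$ and are
\emph{uniform on the whole time axis}. We use the slow variables
\[
s=\eps^{3}t,\qquad z=\eps^{2}x .
\]

\begin{lemma}
\label{key}There is $d>0$ such that, for small $\eps$ and every $s$, one can
choose a bounded number of $g_{j}^{\eps}\in\cG_{0}$ and of points
$x_{j}^{\eps}=\eps^{-2}z_{j}^{\eps}$ with
\begin{equation}
\Big\|w-\sum_{j}g_{j}^{\eps}(\cdot-x_{j}^{\eps})\Big\|=o(1),\qquad
|z_{j}^{\eps}-z_{k}^{\eps}|\geq d\quad(j\neq k), \label{near}
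\end{equation}
and with the following property. Define $\chi_{j}$ by (\ref{cut}) with
$R=1/\eps$. Let $B_{j}=B(x_{j}^{\eps},2/\eps)$ and
$\Omega=\R^{3}\setminus\bigcup B_{j}$, and put
\begin{gather*}
M_{j}^{\eps}=M(g_{j}^{\eps}),\qquad Q_{j}^{\eps}=Q(g_{j}^{\eps}),\qquad
P_{j}^{\eps}=\frac1\eps\int_{B_{j}}\bp\,dx,\\
\cR=\frac1{\eps^{2}}\Big(\|\chi_{0}w\|^{2}+\|\bE-\bE_{w}\|_{L^{2}}^{2}
+\int_{\Omega}e_{1}\,dx\Big).
\end{gather*}
Then
\begin{equation}
\sum_{j}\frac{|P_{j}^{\eps}|^{2}}{2M_{j}^{\eps}}
+\sum_{j<k}\frac{Q_{j}^{\eps}Q_{k}^{\eps}}{4\pi|z_{j}^{\eps}-z_{k}^{\eps}|}
+c\,\cR\leq\cH_{0}+o(1). \label{lower}
\end{equation}
\end{lemma}

\begin{proof}
Since $\cE$ and $\sigma$ are conserved, (\ref{wp}), (\ref{split}) and lemma
\ref{basic}(i) show that $w$ stays bounded in $X$, and that $F(w)$ and
$\int e_{1}$ are $O(\eps^{2})$. Consider the infimum of
\[
\Big\|w-\sum_{j}g_{j}^{\eps}(\cdot-x_{j}^{\eps})\Big\|
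+\sum_{j<k}|x_{j}^{\eps}-x_{k}^{\eps}|^{-1}
\]
over the configurations whose number of terms obeys the bound of lemma
\ref{dec}. By that lemma the infimum is $o(1)$. For $s\neq0$ we choose a
configuration which realizes it within $\eps$. For $s=0$ we take the one in
(\ref{wp}).

It is enough to check the remaining claims along a subsequence of an arbitrary
sequence $(\eps_{n},s_{n})$ with $\eps_{n}\to0$. Since $\cG_{0}$ is compact, we
may assume that the number of terms is constant and that the $g_{j}^{\eps}$
converge. So (\ref{bumps}) holds, and (\ref{sep}) gives the separation in
(\ref{near}). Lemma \ref{inter} with $R=1/\eps$ gives
\[
F(w)\geq\eps^{2}\sum_{j<k}\frac{Q_{j}^{\eps}Q_{k}^{\eps}}
{4\pi|z_{j}^{\eps}-z_{k}^{\eps}|}+c\|\chi_{0}w\|^{2}-o(\eps^{2}).
\]
For a unit vector $\bn$ we have
$\bn\cdot\bp=-a\,\bn\cdot\nabla u+b\,\bn\cdot\bk+\bH\cdot(\bn\times\bE)$. Take
$\bn$ parallel to $P_{j}^{\eps}$. In $L^{2}(B_{j})$ the functions $\nabla u$,
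$b$, $\bE$ differ by $o(1)$ from those of $g_{j}^{\eps}(\cdot-x_{j}^{\eps})$. So
the Cauchy--Schwarz inequality and lemma \ref{laue} give
\[
\eps^{2}|P_{j}^{\eps}|^{2}\leq2\left(M_{j}^{\eps}+o(1)\right)
\int_{B_{j}}e_{1}\,dx .
\]
Inserting the last two inequalities in (\ref{split}), we get (\ref{lower}).
\end{proof}

We rescale the densities by
\[
\tilde e=\eps^{-6}e,\qquad\tilde\bp=\eps^{-7}\bp,\qquad\tilde T=\eps^{-8}T,
\]
and regard them as functions of $(s,z)$. Then (\ref{cons}) becomes
\begin{equation}
\partial_{s}\tilde e+\nabla_{z}\cdot\tilde\bp=0,\qquad
\partial_{s}\tilde\bp+\nabla_{z}\cdot\tilde T=0. \label{cons2}
\end{equation}
By (\ref{near}) we have $\int_{B_{j}}e\,dx=M_{j}^{\eps}+o(1)$ and
$\int_{\Omega}e\,dx=o(1)$. Together with (\ref{mom}) this gives, for
$\tilde B_{j}=B(z_{j}^{\eps},2\eps)$,
\begin{equation}
\begin{gathered}
\int_{\tilde B_{j}}\tilde e\,dz=M_{j}^{\eps}+o(1),\qquad
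\int_{\tilde B_{j}}\tilde\bp\,dz=P_{j}^{\eps},\\
\int(\tilde e+|\tilde\bp|)\,dz\leq C,\qquad
\int_{\R^{3}\setminus\bigcup\tilde B_{j}}(\tilde e+|\tilde\bp|)\,dz=o(1).
\end{gathered}
\label{conc}
\end{equation}

\begin{lemma}
\label{far}Fix $r'>0$ and let $U=\{z:|z-z_{j}^{\eps}|>r'\text{ for all }j\}$.
Put $\bE^{\ast}=\eps^{-4}(\bE-\bE_{w})$. Then, in $L^{2}(U,dz)$,
\[
\eps^{-4}\bE=\sum_{j}\frac{Q_{j}^{\eps}(z-z_{j}^{\eps})}
{4\pi|z-z_{j}^{\eps}|^{3}}+\bE^{\ast}+o(1).
\]
Moreover
\begin{equation}
\int|\bE^{\ast}|^{2}dz+\eps^{-8}\int_{U}\left(e-\tfrac12|\bE|^{2}\right)dz
\leq C\cR,\qquad\eps^{-8}\int_{U}(e+u^{2})\,dz\leq C. \label{ext}
\end{equation}
Finally, $\bE^{\ast}\to0$ weakly$^{\ast}$ in $L^{\infty}(\R;L^{2}(dz))$.
\end{lemma}

\begin{proof}
We have $\bE_{w}=\sum_{j\geq0}\bE_{\chi_{j}w}$. For $j\geq1$ the density
$\rho_{j}$ is supported in $B_{j}$, is bounded in $L^{1}$ and has integral
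$Q_{j}^{\eps}+o(1)$. So on $U$ the field $\eps^{-4}\bE_{\chi_{j}w}$ differs from
the $j$-th Coulomb field by $o(1)|z-z_{j}^{\eps}|^{-2}$. Note that
$\eps^{-8}dz=\eps^{-2}dx$, and that $\cR\leq C$ by (\ref{lower}). The norm of
$\eps^{-4}\bE_{\chi_{0}w}$ in $L^{2}(dz)$ is therefore at most
$C\eps^{-1}\|\chi_{0}w\|^{2}=O(\eps)$. This proves the first claim. Since
$\chi_{0}=1$ on $U$ and $W(u)\leq C(u^{2}+u^{6})$, (\ref{ext}) follows.

By Faraday's law,
\[
\nabla_{z}\cdot\bE^{\ast}=0,\qquad
\nabla_{z}\times\bE^{\ast}=-\eps\,\partial_{s}(\eps^{-4}\bH),
\]
and $\eps^{-4}\bH$ is bounded in $L^{2}(dz)$. Any weak limit of $\bE^{\ast}$ is
thus, for almost every $s$, a square integrable field with zero divergence and
zero curl. Hence it vanishes.
\end{proof}

The points $z_{j}^{\eps}$ need not depend continuously on $s$. We replace them
by local centers of energy. Put
\[
r=\min(1,d/8),\qquad Z_{R}(z)=\zeta(|z|/R)\,z .
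\]
The Jacobian matrix $\nabla Z_{R}$ is symmetric and bounded independently of $R$.

\begin{lemma}
\label{center}For small $\eps$ the number of terms in (\ref{near}) is $N$ for
all $s$, and they can be labelled so that the following holds. Let $R\geq r$,
and consider an interval of time on which the $z_{j}^{\eps}$ are at mutual
distances at least $8R$. Then the equation
\[
\int Z_{R}(z-\bc)\,\tilde e\,dz=0
\]
has exactly one solution $\bc=\bc_{j,R}(s)$ with $|\bc-z_{j}^{\eps}|\leq R/2$.
It is a $C^{1}$ function of $s$, and
\begin{equation}
\mathbb{M}\dot\bc=\int\nabla Z_{R}(z-\bc)\,\tilde\bp\,dz,\qquad
\text{where }\ \mathbb{M}=\int\nabla Z_{R}(z-\bc)\,\tilde e\,dz. \label{cdot}
\end{equation}
Uniformly also in $R$,
\begin{equation}
|\bc-z_{j}^{\eps}|=o(R),\qquad\mathbb{M}=M_{j}^{\eps}I+o(1),\qquad
\dot\bc=P_{j}^{\eps}/M_{j}^{\eps}+o(1). \label{vel}
\end{equation}
\end{lemma}

\begin{proof}
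By (\ref{conc}), the map
$\bc\mapsto\bc+(M_{j}^{\eps})^{-1}\int Z_{R}(z-\bc)\tilde e\,dz$ sends the ball
$|\bc-z_{j}^{\eps}|\leq R/2$ into a concentric ball of radius $o(R)$, with
Lipschitz constant $o(1)$. This gives existence, uniqueness and the first two
estimates in (\ref{vel}).

The map $s\mapsto\tilde e$ is continuous in $L^{1}$. So, by (\ref{conc}) and
(\ref{near}), if $s'$ is close to $s$, each ball $\tilde B_{j}$ at time $s$
meets exactly one of the balls at time $s'$, and conversely. Hence the number of
terms is constant, and it equals $N$ at $s=0$. By (\ref{cons2}) the function
$\int Z_{R}(z-\bc)\tilde e\,dz$ is $C^{1}$ in $(s,\bc)$. The implicit function
theorem and uniqueness show that the centers are locally $C^{1}$ curves. For
$R=r$ they form $N$ disjoint curves defined on $\R$, and these fix the labels.
Differentiating the equation we get (\ref{cdot}). The last estimate in
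(\ref{vel}) follows from (\ref{cdot}) and (\ref{conc}).
\end{proof}

The curves of the main theorem are
\[
\xi_{j}^{\eps}=\bc_{j,r}.
\]
They have bounded velocities, and $\xi_{j}^{\eps}-z_{j}^{\eps}=o(1)$. Thus the
first two statements in (\ref{shape}) are proved.

We also need the asymptotic behavior of (\ref{newton}). It is known (see
\cite{Re}), and we recall the short proof.

\begin{lemma}
\label{ode}The limits $v_{j}=\lim_{s\to+\infty}\dot\xi_{j}(s)$ exist and are
distinct. For $s\geq1$ we have $|\dot\xi_{j}(s)-v_{j}|\leq C/s$ and
\[
\mathcal{K}(s):=\sum_{j}\frac{M_{j}}{2}\Big|\dot\xi_{j}-\frac{\xi_{j}}{s}\Big|^{2}
+V(\xi)\leq\frac Cs .
\]
\end{lemma}

\begin{proof}
Since $\xi\cdot\nabla V=-V$, we find
$\frac{d}{ds}(s\mathcal{K})=-\frac12\sum M_{j}|\dot\xi_{j}-\xi_{j}/s|^{2}\leq0$.
Hence $V\leq\mathcal{K}\leq C/s$. So $|\xi_{j}-\xi_{k}|\geq cs$ and
$|\ddot\xi_{j}|\leq Cs^{-2}$, and the claims follow.
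\end{proof}

\subsection{Proof of the main theorem}

It remains to show that, uniformly for $s\in\R$,
\begin{equation}
M_{j}^{\eps}(s)\to M_{j},\qquad\dot\xi_{j}^{\eps}(s)-\dot\xi_{j}(s)\to0.
\label{goal}
\end{equation}
Indeed $\xi_{j}^{\eps}(0)\to\xi_{j}(0)$, so (\ref{goal}) gives (\ref{traj}) and
completes (\ref{shape}). Moreover $|\xi_{j}-\xi_{k}|\geq c(1+|s|)$ by lemma
\ref{ode}. So the first two terms of (\ref{lower}) add up to $\cH_{0}+o(1)$, and
$\cR\to0$ uniformly, which gives (\ref{rad}).

The transformation
$(\psi,\varphi,\bA)(t)\mapsto(\bar\psi,\varphi,-\bA)(-t)$ preserves (\ref{kgm})
and the profile, and reverses $\bp$. Hence we only consider $s\geq0$. We proceed
as follows.

\begin{itemize}
\item First step: (\ref{goal}) holds on every bounded interval $[0,s_{0}]$.

\item Second step: if $s_{0}$ is large, the masses and the velocities change
little on $[s_{0},\infty)$.
\end{itemize}

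\noindent\textbf{Proof of the first step.} Let
$\zeta_{j}=\zeta(|z-\xi_{j}^{\eps}|/r)$. By (\ref{conc}), the $C^{1}$ functions
\[
\hat M_{j}=\int\zeta_{j}\,\tilde e\,dz,\qquad
\hat P_{j}=\int\zeta_{j}\,\tilde\bp\,dz
\]
differ from $M_{j}^{\eps}$ and $P_{j}^{\eps}$ by $o(1)$. By (\ref{cons2}) and
(\ref{conc}),
\[
\frac{d\hat M_{j}}{ds}=o(1),\qquad
\frac{d\hat P_{j}}{ds}=\int\tilde T\,\nabla\zeta_{j}\,dz+o(1).
\]
In particular $M_{j}^{\eps}\to M_{j}$ and
$Q_{j}^{\eps}=qM_{j}^{\eps}/\omega\to Q_{j}$, uniformly on $[0,s_{0}]$.

Let $\mathbf{C}$ be the Coulomb field of point charges $Q_{k}$ placed at
$\xi_{k}^{\eps}$. Let $\mathcal{T}$ be the symmetric bilinear map with
$\mathcal{T}(\bE,\bE)=\frac12|\bE|^{2}I-\bE\otimes\bE$. All the other terms of
$T$ are bounded by $C(e-\frac12|\bE|^{2})$. So lemma \ref{far} gives, on
$[0,s_{0}]$,
\[
\int\tilde T\,\nabla\zeta_{j}\,dz
=\int\mathcal{T}(\mathbf{C},\mathbf{C})\nabla\zeta_{j}\,dz
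+\ell_{j}^{\eps}+O(\cR)+o(1),
\]
where $\ell_{j}^{\eps}=2\int\mathcal{T}(\mathbf{C},\bE^{\ast})\nabla\zeta_{j}\,dz$.
The first term on the right is $\mathbf{F}_{j}(\xi^{\eps})$. To see this, spread
each charge radially over a ball of radius $r/2$; this does not change
$\mathbf{C}$ on the support of $\nabla\zeta_{j}$. Then integrate by parts, using
$\nabla\cdot\mathcal{T}(\mathbf{C},\mathbf{C})=-(\nabla\cdot\mathbf{C})\mathbf{C}$,
and apply Newton's theorem. Estimating $\cR$ by (\ref{lower}), we obtain
\begin{equation}
\Big|\frac{d\hat P_{j}}{ds}-\mathbf{F}_{j}(\xi^{\eps})-\ell_{j}^{\eps}\Big|
\leq C\left(\cH_{0}-\cH(\xi^{\eps},\hat P)\right)+o(1). \label{force}
\end{equation}

The functions $(\xi^{\eps},\hat P)$ are uniformly Lipschitz on $[0,s_{0}]$. Let
$(\eta,P)$ be their uniform limit along some sequence $\eps\to0$. The
coefficients of $\bE^{\ast}$ in $\ell_{j}^{\eps}$ then converge strongly, so
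$\ell_{j}^{\eps}\to0$ weakly by lemma \ref{far}. Put
$\mathcal{X}=\cH_{0}-\cH(\eta,P)$. From (\ref{vel}) and (\ref{force}) we get,
almost everywhere,
\[
M_{j}\dot\eta_{j}=P_{j},\qquad
|\dot P_{j}-\mathbf{F}_{j}(\eta)|\leq C\mathcal{X}.
\]
Therefore
\[
|\dot{\mathcal{X}}|=\Big|\sum_{j}\dot\eta_{j}\cdot
\big(\dot P_{j}-\mathbf{F}_{j}(\eta)\big)\Big|\leq C\mathcal{X}.
\]
By (\ref{wp}), $\eta$ has the same initial position and velocity as $\xi$, and
$\mathcal{X}(0)=0$. Gronwall's lemma gives $\mathcal{X}\equiv0$. So $\eta$
solves (\ref{newton}), and $\eta=\xi$. The limit does not depend on the
sequence, and the first step is proved.

\bigskip
\noindent\textbf{Proof of the second step.} Choose $0<\delta\leq1$ with
$|v_{j}-v_{k}|\geq8\delta$ for $j\neq k$, and put $Y=4+\max|v_{j}|$. If $s_{0}$
is large and then $\eps$ is small, the first step gives
$|\xi_{j}^{\eps}(s_{0})/s_{0}-v_{j}|\leq\delta/2$. We work on an interval
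$[s_{0},s_{1}]$ on which
\begin{equation}
|\xi_{j}^{\eps}(s)/s-v_{j}|\leq\delta,\qquad j=1,\dots,N. \label{boot}
\end{equation}
The constants $C$, $\gamma$ below do not depend on $s_{0}$, $s_{1}$, $\eps$.

Let $y=z/s$. For a smooth function $f(y)$ we put
\[
I_{f}(s)=\int\left[(f-y\cdot\nabla f)\,\tilde e+\nabla f\cdot\tilde\bp\right]dz.
\]
The two weights are the derivatives of $sf(z/s)$ with respect to $s$ and $z$.
For the functions $f$ that we use they are bounded, together with their first
derivatives. From (\ref{cons2}) we get
\begin{equation}
\frac{dI_{f}}{ds}=\frac1s\int\nabla^{2}f(y):\Sigma\,dz,\qquad
\Sigma=\tilde T-y\otimes\tilde\bp-\tilde\bp\otimes y+\tilde e\,y\otimes y .
\label{dI}
\end{equation}
With $\Psi=\bD\psi+\eps yD_{t}\psi$ and $\bp^{\rm em}=\bE\times\bH$ we can write
\begin{equation}
\Sigma=\Sigma'+\eps^{-8}L\,(I-\eps^{2}y\otimes y), \label{sigma}
\end{equation}
where
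\[
\eps^{8}\Sigma'=\operatorname{Re}(\bar\Psi\otimes\Psi)+T^{\rm em}
-\eps\,(y\otimes\bp^{\rm em}+\bp^{\rm em}\otimes y)
+\eps^{2}e^{\rm em}y\otimes y .
\]

Let $G=G(|y|)$ be defined by $G(0)=G'(0)=0$ and $G''(|y|)=\zeta(|y|/Y)$. It
equals $|y|^{2}/2$ for $|y|\leq Y$ and is an affine function of $|y|$ for
$|y|\geq2Y$. Its Hessian $h$ has the radial eigenvalue $G''$ and the double
tangential eigenvalue $\kappa=G'/|y|\geq G''$. Hence
\[
h:T^{\rm em}\geq(\operatorname{tr}h-2\kappa)\,e^{\rm em}=G''e^{\rm em},\qquad
|hy|\leq2YG'' .
\]
We set $\cD=h:\Sigma'$, and denote by $\perp$ the component orthogonal to $x$.
Since $|\bp^{\rm em}|\leq e^{\rm em}$ and
$|\Psi_{\perp}|\geq|\nabla_{\perp}u|$, for small $\eps$ we have
\begin{equation}
\begin{gathered}
\kappa|\nabla_{\perp}u|^{2}\leq\eps^{8}\cD\leq Ce\quad\text{everywhere},\\
|\Psi|^{2}+\tfrac12e^{\rm em}\leq\eps^{8}\cD\quad\text{and}\quad
|\Sigma'|\leq C\cD\qquad\text{for }|y|\leq Y.
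\end{gathered}
\label{pos}
\end{equation}
Here and below, derivatives of $u$ are taken with respect to $x$.

Fix an interval $[S,S']\subset[s_{0},s_{1}]$ with $S'\leq2S$. For $R\geq1$ put
\[
\Omega_{R}(s)=\{z:|z-\xi_{j}^{\eps}(s)|>R\text{ for all }j\},\qquad
\cA(R)=\int_{S}^{S'}\frac{ds}{s}\int_{\Omega_{R}(s)}\cD\,dz .
\]
The function $\cA$ is nonincreasing, and $0\leq\cA\leq C$ by (\ref{pos}) and
(\ref{ext}). We first estimate the term of (\ref{sigma}) which contains $L$.

\begin{lemma}
\label{lagr}Let $1\leq R\leq S^{1/2}$. Let $\alpha(s,z)$ be a $C^{1}$ function
which vanishes outside $\Omega_{2R}(s)$ and satisfies $|\alpha|\leq C\kappa$ and
$|\partial_{s}\alpha|+|\nabla_{z}\alpha|\leq C/R$. Then
\[
\Big|\int_{S}^{S'}\frac{ds}{s}\int\alpha\,\eps^{-8}L\,dz\Big|
\leq C\eps^{2}\cA(R)+\frac CR .
\]
\end{lemma}

\begin{proof}
The first equation in (\ref{kgm}) gives
\[
L=\tfrac12\partial_{t}(ua)-\tfrac12\nabla_{x}\cdot(u\nabla u)
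+\left(\tfrac12uW'(u)-W(u)\right).
\]
By (\ref{ext}), $\eps^{-8}\int_{\Omega_{1}}u(|a|+|\nabla u|)\,dz\leq C$. So,
after an integration by parts, the first two terms contribute at most $C/R$,
including the boundary terms at $S$ and $S'$.

The third term is $O(u^{4}+u^{6})$. Put
\[
\theta=\kappa^{1/2}\prod_{j}\left(1-\zeta(|z-\xi_{j}^{\eps}|/R)\right).
\]
Then $|\alpha|\leq C\theta^{2}$ and $|\nabla_{x}\theta|\leq C\eps^{2}/R$.
Moreover $\theta=0$ outside $\Omega_{R}$, and $u=\chi_{0}u$ on $\Omega_{R}$. On
the sphere $|x|=\varrho$ we have the Sobolev inequality
\[
\|\beta\|_{L^{2}}\leq C\left(\|\nabla_{\perp}\beta\|_{L^{1}}
+\varrho^{-1}\|\beta\|_{L^{1}}\right),
\]
with $C$ independent of $\varrho$. For $\nu=2,3$, integration along rays gives
\[
\int_{|x|=\varrho}(\chi_{0}u)^{2\nu-2}\leq
C\int(\chi_{0}u)^{2\nu-3}|\nabla(\chi_{0}u)|\,dx
\leq C\|\chi_{0}u\|_{H^{1}}^{2\nu-2}\leq C\eps^{2}.
\]
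We take $\beta=\theta u^{\nu}$, use the Cauchy--Schwarz inequality on the sphere
and integrate in $\varrho$. The result is
\begin{equation}
\int\theta^{2}(u^{4}+u^{6})\,dx\leq C\eps^{2}\int\Big[
\theta^{2}|\nabla_{\perp}u|^{2}+|\nabla_{x}\theta|^{2}u^{2}
+\frac{\theta^{2}u^{2}}{|x|^{2}}\Big]dx. \label{gn}
\end{equation}
Hardy's inequality for $\zeta(|z|/R)\theta u$ shows that
\[
\int\frac{\theta^{2}u^{2}}{|x|^{2}}\,dx\leq
C\int_{|z|\leq2R}\theta^{2}|\nabla u|^{2}dx
+\frac{C\eps^{4}}{R^{2}}\|\chi_{0}u\|_{L^{2}}^{2}.
\]
For $|z|\leq2R$ we have $|y|\leq2/R\leq Y$, and
$|\nabla u|\leq|\Psi|+2\eps R^{-1}|D_{t}\psi|$. By (\ref{pos}) and (\ref{ext}),
the integral on the right side of (\ref{gn}) is therefore at most
$C\eps^{2}\big(\int_{\Omega_{R}}\cD\,dz+R^{-2}\big)$. Since
$\eps^{-8}dz=\eps^{-2}dx$, we conclude that
\[
\eps^{-8}\int|\alpha|(u^{4}+u^{6})\,dz
\leq C\eps^{2}\Big(\int_{\Omega_{R}}\cD\,dz+R^{-2}\Big).
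\]
It remains to integrate in $s$.
\end{proof}

Inside a soliton the integral of $|\Sigma|$ is as large as $\eps^{-2}$, and we
have no quantitative information on the shape of the solution. The next lemma
shows that this region has a favorable sign nevertheless. For this it is
essential to use the center of energy at the same scale as the cut-off.

\begin{lemma}
\label{virial}If $s_{0}$ is large and $1\leq R\leq4S^{1/2}$, then
\[
\int_{S}^{S'}\frac{ds}{s}\int\nabla Z_{R}(z-\bc_{j,R}):\Sigma\,dz
\geq-\frac{CR}{S}.
\]
\end{lemma}

\begin{proof}
By (\ref{boot}) the $\xi_{j}^{\eps}$ are at mutual distances at least
$6\delta S$, so $\bc=\bc_{j,R}$ is defined on $[S,S']$. Let
$\mathcal{V}=\int Z_{R}(z-\bc)\cdot\tilde\bp\,dz$. Then $|\mathcal{V}|\leq CR$
and, by (\ref{cons2}) and (\ref{cdot}),
\[
\dot{\mathcal{V}}=\int\nabla Z_{R}(z-\bc):\tilde T\,dz
-\dot\bc\cdot\mathbb{M}\dot\bc .
\]
On the support of $Z_{R}(z-\bc)$ we have $y=\bc/s+O(R/s)$, and $y$ is bounded.
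Using $\int(\tilde e+|\tilde\bp|)\,dz\leq C$ and (\ref{cdot}) again, we get
\[
\int\nabla Z_{R}(z-\bc):\Sigma\,dz=\dot{\mathcal{V}}
+\Big(\dot\bc-\frac\bc s\Big)\cdot\mathbb{M}\Big(\dot\bc-\frac\bc s\Big)
+O(R/s).
\]
The matrix $\mathbb{M}$ is positive by (\ref{vel}), and
$\int_{S}^{S'}\dot{\mathcal{V}}\,ds/s=O(R/S)$ by an integration by parts.
\end{proof}

\begin{lemma}
\label{mono}There is $0<\gamma\leq1/4$ such that, for $s_{0}$ large and $\eps$
small,
\[
\cA(S^{1/2})\leq2\left[I_{G}(S')-I_{G}(S)\right]+CS^{-\gamma}.
\]
\end{lemma}

\begin{proof}
Let $S^{1/4}\leq R\leq S^{1/2}$ and write
\[
h=\sum_{j}\nabla Z_{4R}(z-\bc_{j,4R})+h_{R}.
\]
Outside $\Omega_{16R}$ we have $|y|\leq Y$, so $h=I$ there. Since
$|\bc_{j,4R}-\xi_{j}^{\eps}|=o(R)$, the matrix $h_{R}$ vanishes outside
$\Omega_{2R}$. It equals $h$ on $\Omega_{16R}$ and it is bounded. So by
(\ref{pos})
\[
\int_{S}^{S'}\frac{ds}{s}\int h_{R}:\Sigma'\,dz
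\geq\cA(16R)-C\left[\cA(R)-\cA(16R)\right].
\]
The function $\alpha=h_{R}:(I-\eps^{2}y\otimes y)$ satisfies the assumptions of
lemma \ref{lagr}, because the centers have bounded velocities and $hy=0$ for
$|y|\geq2Y$. We now combine (\ref{dI}), (\ref{sigma}) and lemmas \ref{lagr} and
\ref{virial}. For small $\eps$ we obtain
\[
J:=I_{G}(S')-I_{G}(S)+CS^{-1/4}
\geq\tfrac12\cA(16R)-C_{1}\left[\cA(R)-\cA(16R)\right].
\]
With $\vartheta=2C_{1}/(2C_{1}+1)<1$ this reads
\[
\cA(16R)\leq\vartheta\cA(R)+2(1-\vartheta)J .
\]
The number $J$ does not depend on $R$. We iterate, starting from $R=S^{1/4}$.
Let $n\geq1$ be the largest integer with $16^{n}\leq S^{1/4}$. Then
\[
0\leq\cA(S^{1/2})\leq\cA(16^{n}S^{1/4})\leq C\vartheta^{n}
+2(1-\vartheta^{n})J .
\]
Dividing by $1-\vartheta^{n}\in[1-\vartheta,1]$, we get
$\cA(S^{1/2})\leq2J+C\vartheta^{n}$. Finally $\vartheta^{n}\leq CS^{-\gamma}$
for a suitable $\gamma$.
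\end{proof}

We can now complete the second step. Let $f$ be one of the functions
\begin{equation}
\zeta\Big(\frac{|y-v_{j}|}{2\delta}\Big),\qquad
y^{i}\,\zeta\Big(\frac{|y-v_{j}|}{2\delta}\Big),\quad i=1,2,3. \label{tests}
\end{equation}
By (\ref{boot}), $\nabla^{2}f(z/s)$ vanishes within distance $\delta s$ of every
$\xi_{k}^{\eps}$. It also vanishes for $|y|\geq Y$. We use (\ref{dI}),
(\ref{sigma}), (\ref{pos}) and lemma \ref{lagr} with $R=S^{1/2}$, and then lemma
\ref{mono}:
\[
|I_{f}(S')-I_{f}(S)|\leq C\cA(S^{1/2})+CS^{-1/2}
\leq C_{2}\left[I_{G}(S')-I_{G}(S)\right]+CS^{-\gamma}.
\]
Given $s\in[s_{0},s_{1}]$, we divide $[s_{0},s]$ at the points $2^{n}s_{0}$ and
add these inequalities. We get
\begin{equation}
|I_{f}(s)-I_{f}(s_{0})|\leq C_{2}\left[I_{G}(s)-I_{G}(s_{0})\right]
+Cs_{0}^{-\gamma}. \label{sum}
\end{equation}

By (\ref{conc}) and (\ref{lower}),
\[
I_{G}(s)=\sum_{j}\Big(\frac{\xi_{j}^{\eps}\cdot P_{j}^{\eps}}{s}
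-\frac{M_{j}^{\eps}|\xi_{j}^{\eps}|^{2}}{2s^{2}}\Big)+o(1)
\leq\sum_{j}\frac{|P_{j}^{\eps}|^{2}}{2M_{j}^{\eps}}+o(1)\leq\cH_{0}+o(1).
\]
At $s=s_{0}$ the same formula and the first step give
$I_{G}(s_{0})=\cH_{0}-\mathcal{K}(s_{0})+o(1)$. By lemma \ref{ode}, the right
side of (\ref{sum}) is at most $Cs_{0}^{-\gamma}+o(1)$. Here $o(1)$ may depend
on $s_{0}$, but not on $s$ or $s_{1}$.

For the functions (\ref{tests}), by (\ref{conc}) and (\ref{boot}), $I_{f}$ is
equal up to $o(1)$ to $M_{j}^{\eps}$ or to a component of $P_{j}^{\eps}$. At
time $s_{0}$ these quantities converge to $M_{j}$ and
$M_{j}\dot\xi_{j}(s_{0})$. Using (\ref{vel}) and lemma \ref{ode}, we conclude
that on $[s_{0},s_{1}]$
\begin{equation}
|M_{j}^{\eps}(s)-M_{j}|+|\dot\xi_{j}^{\eps}(s)-v_{j}|
\leq Cs_{0}^{-\gamma}+o(1). \label{end}
\end{equation}

For $s_{0}$ large and $\eps$ small the right side is less than $\delta/2$. The
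vector $\xi_{j}^{\eps}(s)/s$ is a convex combination of
$\xi_{j}^{\eps}(s_{0})/s_{0}$ and of the mean of $\dot\xi_{j}^{\eps}$ over
$[s_{0},s]$. So (\ref{boot}) holds on $[s_{0},s_{1}]$ with $\delta/2$ in place
of $\delta$. By continuity, (\ref{boot}) and (\ref{end}) hold on all of
$[s_{0},\infty)$.

Together with the first step and lemma \ref{ode}, this gives
\[
\limsup_{\eps\to0}\ \sup_{s\geq0}\left(|M_{j}^{\eps}(s)-M_{j}|
+|\dot\xi_{j}^{\eps}(s)-\dot\xi_{j}(s)|\right)\leq Cs_{0}^{-\gamma}.
\]
Letting $s_{0}\to\infty$ we obtain (\ref{goal}), and theorem \ref{main} is
proved.\ \rule{0.5em}{0.5em}

\end{document}
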